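# A Doplicher–Roberts theorem for locally compact groups and measured groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize intrinsically the symmetric W\*-tensor categories of square-integrable representations of measured groupoids, and among them those of locally compact groups. The axioms say that Frobenius reciprocity holds on a dense domain. No fibre functor, unit object or dualizable object is assumed. This gives the non-commutative Gelfand duality proposed by Henry in the setting of separable W\*-categories.

## 1. Introduction

Henry [He] recovered a Boolean locally separated topos from its symmetric monoidal category of square-integrable Hilbert spaces. He asked for an intrinsic characterization of the categories that come from groupoids, which would extend both Gelfand duality and the Doplicher–Roberts theorem.

The known results are of two kinds.

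* Doplicher and Roberts [DR] construct a fibre functor, and hence a compact group, from a symmetric tensor C\*-category with conjugates and simple unit. Baez [Ba] and Vasselli [Va] treat non-simple units. These results, like the recent W\*-formulation in [MW], require generation by dualizable objects, which forces compactness.
* For non-compact groups, Tatsuuma's duality [Tat] starts from the underlying Hilbert spaces. Doplicher, Pinzari and Roberts [DPR] assume additional structure encoding a multiplicative unitary. Henry starts from the topos.

We construct the fibre functor with neither kind of hypothesis.

### Definitions

A *tensor category* is a nonzero W\*-category $\mathcal C$ with separable preduals, countable direct sums, subobjects and a generator. It carries a symmetric tensor product that is normal in each variable and has unitary constraints. We do not require a unit, but we require that for each $A\ne0$ some $A\otimes Y$ is nonzero. We suppress constraints and identity factors: a morphism acts on its own tensor factors ("legs") and trivially on the others.

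We call $\mathcal C$ **densely rigid** if it admits an involutive antilinear symmetric tensor \*-functor $Y\mapsto\bar Y$ and data satisfying (T), (R) and (S).

**(T) Partial traces.** There are additive, homogeneous, normal, faithful maps $\operatorname{Tr}_Y$ from $\operatorname{End}(A\otimes Y)_+$ to the extended positive cone of $\operatorname{End}(A)$. For $f:A'\to A$ and isometries $v:Y\to Y'$,
$$\operatorname{Tr}_Y(f^*af)=f^*\operatorname{Tr}_Y(a)f,\qquad \operatorname{Tr}_{Y'}(vav^*)=\operatorname{Tr}_Y(a),$$
$$\operatorname{Tr}_Y(1\otimes a)=1\otimes\operatorname{Tr}_Y(a),\qquad \operatorname{Tr}_{Y\otimes Z}=\operatorname{Tr}_Y\operatorname{Tr}_Z .$$

Call $y:A\otimes Y\to B$ *$Y$-finite* if $\operatorname{Tr}_Y(y^*y)$ is bounded.

**(R) Reciprocity.** Each $Y$-finite $y$ has a *bend* $y^\flat:A\to B\otimes\bar Y$, linear in $y$, such that:

1. $y^{\flat*}y^\flat=\operatorname{Tr}_Y(y^*y)$.
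2. $(b\,y\,(f\otimes v))^\flat=(b\otimes\bar v^*)\,y^\flat f$ for all morphisms $b,f,v$, and $(1\otimes y)^\flat=1\otimes y^\flat$.
3. $y^{\flat*}$ is $\bar Y$-finite with bend $y^*$. Bending two legs successively agrees with bending their tensor product.
4. If $z:A'\otimes Y\to B'$ is also $Y$-finite, then $yz^*=z^{\flat*}y^\flat$ as morphisms $A\otimes B'\to B\otimes A'$. The left side is composed along $Y$ and the right side along $\bar Y$.

**(S) Semifiniteness.** The morphisms out of $Y\otimes Z$ that are finite in both legs have no common kernel.

For Hilbert spaces, $y=\sum y_i\otimes e_i^*$ has bend $\sum y_i\otimes\bar e_i$, and both sides of (R4) equal $\sum y_i\otimes z_i^*$. Thus (T) and (R) hold for the representations of any group, and (S) expresses local compactness. The sign in (R4) excludes fermions. Axiom (T) is modelled on the traces of Joyal, Street and Verity.

A *measured groupoid* is a standard Borel groupoid $\mathcal G\rightrightarrows S$ with a proper Borel Haar system $(\lambda^x)$ and a quasi-invariant measure $\mu$ [Co]. Its regular representation is $\lambda=(L^2(\mathcal G^x,\lambda^x))_x$. Let $\operatorname{Rep}_\lambda(\mathcal G)$ be the category of subrepresentations of countable multiples of $\lambda$, modulo null sets.

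### Results

**Theorem A.** *A tensor category is densely rigid if and only if it is equivalent, as a symmetric W\*-tensor category, to $\operatorname{Rep}_\lambda(\mathcal G)$ for a measured groupoid $\mathcal G$. The groupoid is unique up to Morita equivalence.*

Here two groupoids are Morita equivalent if, up to null sets, both are reductions of one measured groupoid to sets meeting almost every orbit.

**Theorem B.** *A tensor category is equivalent to $\operatorname{Rep}_\lambda(G)$ for a second countable locally compact group $G$ if and only if it is densely rigid and the tensor product induces faithful normal homomorphisms*
$$\operatorname{End}(Y)\,\bar\otimes\,\operatorname{End}(Z)\to\operatorname{End}(Y\otimes Z).$$
*The group is unique up to topological isomorphism.*

No unimodularity, amenability or type I hypothesis is made. We use [DR] in the proof. We do not treat the continuous (localic) version of Henry's question.

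The main difficulty is to find a permutation-invariant, locally normal state on an infinite tensor power of an object, as a substitute for a vector. Section 3 proves a dimension-free de Finetti theorem. Section 4 constructs a way to duplicate an object with almost no loss. Section 5 combines them to produce the state. Sections 6 and 7 derive the fibre functor and the groupoid.

## 2. Preliminaries

### Necessity in Theorem A

In $\operatorname{Rep}_\lambda(\mathcal G)$, define conjugates, partial traces and bends fibrewise. Then (T) and (R) hold. It suffices to check (S) for $Y=Z=\lambda$.

Choose symmetric Borel sets $K_l\uparrow\mathcal G$ with $\sup_x\lambda^x(K_l)<\infty$. For Borel $K\subset K_l$ put $(c_Kv)(\gamma)=\langle1_{\gamma K},v\rangle$. These intertwiners are bounded by Schur's test and have no common kernel. For $y=1_{K_l}(\gamma_1^{-1}\gamma_2)(c_K\otimes c_{K'})$,
$$y^*y=\iint 1_{K_l}(\gamma_1^{-1}\gamma_2)\;|1_{\gamma_1K}\rangle\langle1_{\gamma_1K}|\otimes|1_{\gamma_2K'}\rangle\langle1_{\gamma_2K'}|\;d\lambda^xd\lambda^x .$$
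Both partial traces are bounded, and these $y$ have no common kernel. ∎

From now on $\mathcal C$ is densely rigid, and $W$ is a countably infinite multiple of a generator. Every object embeds in $W$, and tensoring with $W$ is faithful. By polarization, $\operatorname{Tr}_Y(z^*y)=z^{\flat*}y^\flat$ for finite $y,z$ with the same target.

**Lemma 1.**

(a) *A sequence of $Y$-finite projections increases to $1_{A\otimes Y}$.*

(b) *If $A\neq0$, then $A^{\otimes n}\ne0$. Also $W\otimes W\cong W$.*

(c) *If $z:E\otimes Y\to B$ is $Y$-finite and $a\in\operatorname{End}(Y\otimes V)_+$, then $zaz^*\le\|z^\flat\|^2\operatorname{Tr}_Y(a)$.*

(d) *If $a\in\operatorname{End}(V\otimes Y)$, $b\in\operatorname{End}(Y\otimes V')$ and their adjoints are $Y$-finite, then $\operatorname{Tr}_Y(ab)=\operatorname{Tr}_Y(ba)$ on $V\otimes V'$.*

*Proof.* (a) By (S), some sum $\sum\varepsilon_iy_i^*y_i$ is injective with bounded partial trace. Take its spectral projections.

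(b) Choose $Y$ with $Y\otimes A\ne0$. Bending a nonzero $A$-finite endomorphism gives a nonzero morphism $Y\to Y\otimes A\otimes\bar A$. So $A\otimes\bar A\neq0$, and iterating proves the first claim. Bending $Y$ instead shows that $W\otimes W$ is a generator. It has infinite multiplicity, so it is isomorphic to $W$.

(c) If $y=a^{1/2}$ is finite, (R4) gives $zaz^*=y^{\flat*}z^\flat z^{\flat*}y^\flat$, which proves the claim. In general, compress by spectral projections of $\operatorname{Tr}_Y(a)$ and pass to the limit.

(d) By (R3), $(a^*)^{\flat*}$ and $b^{\flat*}$ are $(Y\otimes\bar Y)$-finite, with bends $a^\flat$ and $(b^*)^\flat$. Now (R4) reads $(a^*)^{\flat*}b^\flat=(b^*)^{\flat*}a^\flat$. ∎

### Modular theory

We use standard forms [Ta]. We write $a\psi^{1/2}$ for GNS vectors and $\psi^{it}\chi^{-it}$ for Connes cocycles. Inner products are linear in the second variable. Weights are normal, faithful and semifinite. For an operator-valued weight $\operatorname{Tr}:M\to N$ we use two facts.

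**(H1)** [Haa] The modular group of $\psi\circ\operatorname{Tr}$ extends that of $\psi$ and commutes with $\operatorname{Tr}$. Composition with $\operatorname{Tr}$ preserves Connes cocycles.

**(H2)** [EN] If $\operatorname{Tr}(y^*y)$ is bounded, then $\ell(y)b\psi^{1/2}=yb(\psi\circ\operatorname{Tr})^{1/2}$ defines a right $N$-linear operator $L^2(N)\to L^2(M)$, independent of $\psi$. The ranges of these operators are total, and $\ell(z)^*\ell(y)=\operatorname{Tr}(z^*y)$.

By (T), $\operatorname{End}(Y)$ lies in the centralizer of $\psi\circ\operatorname{Tr}_Y$.

## 3. A dimension-free de Finetti theorem

Put $\delta=1/22$. Let $k\in\operatorname{End}(X\otimes X)$ be self-adjoint and flip-invariant. Put $H_n=\sum_{i<j}k_{ij}$ on $X^{\otimes n}$, let $E_n$ be the top of its spectrum, and let $e_n=E_n/\binom n2$. By averaging, $e_n$ decreases to a limit $e_\infty$.

**Theorem 2.** *If $\|k\|\le1$ and $\|\operatorname{Tr}_1(k^2)\|\le1$, then $e_n\le\max(e_\infty,0)+O(n^{-\delta})$, with an absolute constant.*

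*Proof.* Let $n$ be large, $w=n^{-\delta}$ and $e=e_n$. We prove
$$e\ge4w\quad\Longrightarrow\quad e_{n+1}\ge e-O(w/n).\tag{1}$$
The theorem follows by induction, since $\sum_{m\ge n}m^{-1-\delta}=O(n^{-\delta})$.

Add a leg $0$. Write $\operatorname{Tr}=\operatorname{Tr}_0$, $H=H_n$ and $\kappa=\frac1n\sum_{j=1}^nk_{0j}$, so that $H_{n+1}=H+n\kappa$. Choose a smooth $0\le f\le1$, supported in $[e-2w,2]$ and equal to $1$ on $[e-w,1]$, with
$$f(x)=\int\hat f(s)(e^{isx}-1)\,ds,\qquad\int|\hat f(s)|\langle s\rangle^7ds=O(w^{-9}),$$
where $\langle s\rangle=1+|s|$. Put $G=f(\kappa)$.

*Step 1: a commutator bound.* Let $\mathfrak B$ consist of the endomorphisms $a$ of $X^{\otimes(n+1)}$ with $a,a^*$ finite in leg $0$. It is a Banach algebra under
$$|a|=\max(\|a\|,\|a^\flat\|,\|(a^*)^\flat\|);$$
completeness follows from lower semicontinuity of normal weights. Also $\|\operatorname{Tr}(ab)\|\le|a||b|$. We adjoin a unit when needed.

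Let $\mathfrak B_j$ be the image of the corresponding algebra with leg $j$ omitted. Put
$$N(a)=|a|+n\max_{j\ge1}\operatorname{dist}(a,\mathfrak B_j).$$
Then $N(ab)\le2N(a)N(b)$. Lemma 1(d) gives $\operatorname{Tr}[k_{0j},b]=0$ for $b\in\mathfrak B_j$. Hence
$$\|\operatorname{Tr}[\kappa,b]\|\le2N(b)/n\qquad(b\in\mathfrak B).\tag{2}$$

Let $a,b$ be self-adjoint with $|a|,|b|\le1$. Writing $e^{isa}-1=g(a)a$ with $\|g\|_\infty\le|s|$ gives $|e^{isa}|\le\langle s\rangle$. Duhamel's formula then gives $|e^{isa}-e^{isb}|\le\langle s\rangle^3|a-b|$. Therefore
$$N(e^{is\kappa})=O(\langle s\rangle^3),\qquad|f(a)-f(b)|=O(w^{-9})|a-b|.\tag{3}$$

In $[H,\kappa]=\frac1n\sum_{i\ne j}[k_{ij},k_{0j}]$, only $2(n-1)$ terms involve a given leg other than $0$. So $N([H,\kappa])\le6n$. Now use
$$[H,e^{it\kappa}]=i\int_0^te^{iu\kappa}[H,\kappa]e^{i(t-u)\kappa}du,\qquad[e^{is\kappa},b]=i\Big[\kappa,\int_0^se^{iu\kappa}be^{i(s-u)\kappa}du\Big].$$
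With (2) and (3), these bound $\|\operatorname{Tr}[e^{is\kappa},[H,e^{it\kappa}]]\|$ by $O(\langle s\rangle^7\langle t\rangle^7)$. Integrating,
$$\|\operatorname{Tr}[G,[H,G]]\|=O(w^{-18}).\tag{4}$$

*Step 2: a lower bound.* Choose a state $\varphi$ on $\operatorname{End}(X^{\otimes n})$, not necessarily normal, with $\varphi(H)=E_n$. Write $\|a\|_\varphi^2=\varphi(a^*a)$.

For some $i$, the operator $\kappa_i=\frac1n\sum_{j\ne0,i}k_{ij}$ has expectation at least $e-1/n\ge e-w/2$. So its spectral projection for $[e-w,1]$ has probability at least $w/2$, and $\|f(\kappa_i)\kappa_i\|_\varphi\ge w^{3/2}$. Hence $\|f(\kappa_i)k_{ij}\|_\varphi\ge w^{3/2}$ for some $j$.

Replace $\kappa_i$ by $\kappa_i-k_{ij}/n$, which does not involve leg $j$. Lemma 1(c) gives
$$k_{ij}\,f(\kappa_i-k_{ij}/n)^2\,k_{ij}\le\operatorname{Tr}f\big(\kappa-(k_{0i}+k_{0j})/n\big)^2 .$$
By (3), both changes of argument cost $O(w^{-9}/n)=O(w^{13})$. Thus
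$$\varphi(\operatorname{Tr}G^2)\ge w^3/4.\tag{5}$$

*Step 3.* We have $G(H+n\kappa)G\le E_{n+1}G^2$ and $G\kappa G\ge(e-2w)G^2$. Use the IMS localization identity $2GHG=G^2H+HG^2+[G,[H,G]]$, together with $\varphi(aH)=\varphi(Ha)=E_n\varphi(a)$. By (4),
$$\big(E_{n+1}-E_n-n(e-2w)\big)\,\varphi(\operatorname{Tr}G^2)\ge-O(w^{-18}).$$
Since $w^{-21}=nw$, (5) yields $E_{n+1}\ge E_n+ne-O(nw)$. This is (1). ∎

Jeronimo, Wu and Xu [JWX] prove a dimension-free Hilbert–Schmidt de Finetti theorem for bosonic states, with rate $n^{-1/2}$, and leave the exchangeable case open. Theorem 2 settles it.

**Corollary C.** *The two-site marginal of a permutation-invariant state on $(\mathbb C^d)^{\otimes n}$ is within Hilbert–Schmidt distance $O(n^{-\delta})$ of a mixture of states $\rho\otimes\rho$, uniformly in $d$.*

*Proof.* For $d\le n^{1/4}$ use the trace-norm bound $O(d^2/n)$ of [CKMR]. Otherwise test against self-adjoint flip-invariant $k$ with $\|k\|_2\le1$. Here $e_\infty=\max_\rho\operatorname{tr}(k\,\rho^{\otimes2})\ge-1/d$, and Theorem 2 applies. ∎

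## 4. Duplication with almost no loss

The idea comes from the boundary theory of random walks (Kesten, Avez, Kaimanovich–Vershik): once the information at infinity is known, the spectral gap disappears.

For a nonempty finite set $I$ of indices put $M_I=\operatorname{End}(W^{\otimes I})$. We identify $I$ with $W^{\otimes I}$. Juxtaposition denotes disjoint union.

**Lemma 3.** *There are $D<\infty$ and compatible faithful normal states $\omega_I$ on $M_I$, for $I\subset\{1,2,\dots\}$, with $\omega_{BC}\le D^{|B|}\,\omega_C\circ\operatorname{Tr}_B$.*

*Proof.* We first construct a $W$-finite coisometry $z:E\otimes W\to W$ such that $a\mapsto zaz^*$ is faithful on every $\operatorname{End}(W\otimes V)_+$.

By spectral cut-off and exhaustion, $W=\bigoplus A_i$ with $W$-finite coisometries $y_i:W\otimes W\to A_i$. Replace $y_i$ by $m^{-1/2}\sum_{r\le m}y_i(v_r^*\otimes v_r^*)$, where the $v_r\in\operatorname{End}(W)$ are isometries with orthogonal ranges. This is still a coisometry, and the norm of its bend is divided by $\sqrt m$. So we may assume $\|y_i^\flat\|\le1$. Their direct sum is a finite coisometry $z_1$ onto $W$.

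Next take countably many finite morphisms $W\otimes W\to W$ with no common kernel. Rescale them and assemble them into a finite contraction $z_0:(\bigoplus W)\otimes W\to W$. Then $a^{1/2}z_0^*=0$ implies $1_W\otimes a^{1/2}=0$, hence $a=0$. Take $z=(z_0,(1-z_0z_0^*)^{1/2}z_1)$.

A faithful normal state $\chi$ on $M_I$ has a faithful normal extension to $M_J$ for $J\supset I$. Indeed, in a faithful normal representation of $M_J$, the vectors dominated on $M_I$ by a multiple of $\chi$ are dense. A weighted sum of their functionals is faithful and is dominated by $\chi$ on $M_I$. Add a normal extension of the remainder.

Thus there are compatible faithful normal states $\chi_I$. Put $\omega_I(a)=\chi_I(z^{\otimes I}az^{*\otimes I})$ and apply Lemma 1(c) to each leg of $B$. ∎

Define
$$u_t(B|C)=(\omega_C\circ\operatorname{Tr}_B)^{it}\,\omega_{BC}^{-it},\qquad d(B;R|C)=\sup_{|t|\le1}\|u_t(B|C)-u_t(B|RC)\|_\omega .$$
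On $M_{RBC}$ we use the weights
$$\rho=\omega_{RC}\circ\operatorname{Tr}_B,\qquad\sigma=\omega_{BC}\circ\operatorname{Tr}_R,\qquad\theta=\omega_C\circ\operatorname{Tr}_{RB}.$$
By (H1), $\omega(u_t(R|C)^*u_t(R|BC))=\omega(\rho^{it}\theta^{-it}\sigma^{it}\omega^{-it})$. By modular invariance of $\omega$, its complex conjugate is $\omega(u_{-t}(B|C)^*u_{-t}(B|RC))$. Hence
$$d(B;R|C)=d(R;B|C).\tag{6}$$

**Lemma 4.** *For every $\varepsilon>0$ there are disjoint nonempty $R,X_1,X_2$ with $d(X_2;R|X_1)<\varepsilon$ and $d(X_1;R|X_2)<\varepsilon$.*

*Proof.* Fix $B$. Let $\xi=\omega_{BC}^{1/2}$, and let $\Delta$ be the relative modular operator with
$$\|\Delta^{1/2}a\xi\|^2=\omega_C(\operatorname{Tr}_B(aa^*)).$$
Then $\Delta^{it}\xi=u_t(B|C)\xi$. Lemma 3 gives $|\langle\xi,a\xi\rangle|^2\le D^{|B|}\|\Delta^{1/2}a\xi\|^2$, so $\|\Delta^{-1/2}\xi\|^2\le D^{|B|}$. Thus $q(B|C)=\langle\xi,\Delta^{-1/2}\xi\rangle$ is bounded independently of $C$.

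We use Petz's resolvent argument. For $C\subset C'$, the isometry $V:a\xi\mapsto a\xi'$ preserves the closed quadratic form above. For $s>0$,
$$\langle\xi,(s+\Delta)^{-1}\xi\rangle=\max_\zeta\big(2\operatorname{Re}\langle\xi,\zeta\rangle-s\|\zeta\|^2-\|\Delta^{1/2}\zeta\|^2\big).$$
Testing the primed maximum at $V(s+\Delta)^{-1}\xi$ gives
$$\langle\xi',(s+\Delta')^{-1}\xi'\rangle-\langle\xi,(s+\Delta)^{-1}\xi\rangle\ge s\|(s+\Delta')^{-1}\xi'-V(s+\Delta)^{-1}\xi\|^2.\tag{7}$$
The integral of the left side against $s^{-1/2}ds/\pi$ is $q(B|C')-q(B|C)$. So $q$ increases with $C$.

Fix also $C_0$. We claim that there is $\eta>0$ such that
$$C\supset C_0,\quad q(B|CJ)-q(B|C)<\eta\quad\Longrightarrow\quad d(B;J|C)<\varepsilon/2.\tag{8}$$
Take a sequence of pairs $C\subset C'=CJ$ for which the difference tends to $0$. By (7), along a subsequence $f(\Delta')\xi'-Vf(\Delta)\xi\to0$ for $f(x)=(s+x)^{-1}$ and almost every $s$. The same then holds for all $f\in C_0[0,\infty)$.

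The spectral measures are uniformly tight in $(0,\infty)$. At $0$ this follows from the bound on $\Delta^{-1/2}\xi$. At $\infty$ it follows because $\langle\xi,s(s+\Delta)^{-1}\xi\rangle$ is at least its value for $C_0$. So the convergence holds for $f(x)=x^{it}$, uniformly in $|t|\le1$. This proves (8).

For the pair $(B,C_0)$, the numbers $q_m=\sup_{I\subset[m,\infty)}q(B|C_0I)$ decrease to a limit $q_\infty$. Call $m$ *large* if $q_m<q_\infty+\eta/2$. Call $I$ *full* if $q(B|C_0I)>q_\infty-\eta/2$. Full sets exist arbitrarily far out, and their supersets are full. If $m$ is large, $I$ is full and $IJ\subset[m,\infty)$, then (8) gives $d(B;J|C_0I)<\varepsilon/2$.

Choose $m>2$ large for the pairs $(\{1\},\{2\})$ and $(\{2\},\{1\})$, and put $R=\{m\}$. Choose $m'>m$ large for $(R,\{1,2\})$. Choose disjoint $I_1,I_2\subset[m',\infty)$ full for all three pairs, and put $X_i=\{i\}I_i$. By (6) and the triangle inequality,
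$$d(X_2;R|X_1)=d(R;X_2|X_1)\le d(\{2\};R|X_1)+d(R;I_2|\{1,2\}I_1)<\varepsilon.$$
The other bound is symmetric. ∎

For $a$ in the definition algebra $\mathfrak m_\sigma$ of a weight $\sigma$, put $\iota(a)=\Delta_\sigma^{1/4}a\sigma^{1/2}$. The closure of $\iota(\mathfrak m_\sigma^+)$ is the natural positive cone.

**Proposition 5.** *For every $\varepsilon>0$ there are objects $R,X\cong W$, a faithful normal state $\omega_X$ on $\operatorname{End}(X)$, and an isometry $U:X\to X\otimes X\otimes E$ with the following property. For $a\in\operatorname{End}(R\otimes X)$ put*
$$P(a)=\tfrac12U^*(a_1+a_2)U,$$
*where $a_j$ acts on $R$ and the $j$-th copy of $X$. Put $\sigma=\omega_X\circ\operatorname{Tr}_R$. Then $\iota(a)\mapsto\iota(P(a))$ extends to a positive contraction $T$ with $\|T\|>1-\varepsilon$.*

*Proof.* Suppose first that $d(B;R|C)\le\varepsilon'$. Put $N=M_{RC}\subset M=M_{RBC}$, $\xi=\omega_{RBC}^{1/2}$ and $\sigma_N=\sigma|_N$. Then $\theta=\sigma_N\circ\operatorname{Tr}_B$.

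We recall the Accardi–Cecchini expectation [AC]. Let $V:b\sigma_N^{1/2}\mapsto b\sigma^{1/2}$ and $V'=JVJ$. Then $\mathcal E(a)=V'^*aV'$ maps $M$ to $N$, satisfies $\sigma_N\circ\mathcal E=\sigma$, and acts on GNS vectors as $V'^*$. Since $\Delta_\sigma^{1/2}V\supset V'\Delta_{\sigma_N}^{1/2}$, interpolation gives an analytic family of contractions
$$V_z=\Delta_\sigma^zV\Delta_{\sigma_N}^{-z}\quad(0\le\operatorname{Re}z\le\tfrac12),\qquad V_{1/2}=V'.$$
Consequently $\iota(\mathcal E(a))=V_{1/4}V_{1/4}^*\iota(a)$.

*A formula for $\mathcal E$.* By Lemma 3, the cocycle $g_{it}=u_t(B|C)^*=\sigma^{it}\theta^{-it}$ extends to a bounded analytic function $g_z\in M_{BC}$ on the same strip [Ta, VIII.3]. Put $g=g_{1/2}$.

For $b$ in the Tomita algebra of $\sigma_N$, write $b\sigma_N^{1/2}=\sigma_N^{1/2}b'$. The function $t\mapsto\sigma^{it}gb\,\theta^{-it}$ continues analytically to $t=i/2$, where it equals $b'$. Therefore
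$$gb\,\theta^{1/2}=\sigma^{1/2}b'=V'b\sigma_N^{1/2}.$$
Taking norms gives $\operatorname{Tr}_B(g^*g)=1$, and then $V'=\ell(g)$. So $g^\flat$ is an isometry not involving $R$, and $\mathcal E(a)=g^{\flat*}ag^\flat$.

*A lower bound.* Let $\Delta=\Delta_{\rho,\omega}$. Choose a spectral truncation $\xi'$ of $\xi$ to a compact subset of $(0,\infty)$, with $\|\xi-\xi'\|\le\varepsilon'$. Write $u_t=u_t(B|C)$. Since $\Delta^{it}\xi=u_t(B|RC)\xi$,
$$\|\Delta^{it}\xi'-u_t\xi\|\le2\varepsilon'\qquad(|t|\le1).\tag{9}$$
Consider the analytic functions
$$F(z)=\langle\xi,V_z\omega_{RC}^{1/2}\rangle,\qquad\Phi(z)=\langle g_z^*\xi,\Delta^z\xi'\rangle .$$
For $z=\frac12+it$, (H1) gives $\|\Delta^{1/2}g_z^*\xi\|^2=\rho(g_z^*g_z)=1$. So both functions are bounded by $1$ on the strip. For the same $z$, (H2) gives $V_z\omega_{RC}^{1/2}=g_z\rho^{1/2}u_t$. Applying $J$,
$$F(z)=\langle\Delta^{1/2}g_z^*\xi,u_t\xi\rangle,\qquad\Phi(z)=\langle\Delta^{1/2}g_z^*\xi,\Delta^{it}\xi'\rangle .$$
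Also $\Phi(it)=\langle u_t\xi,\Delta^{it}\xi'\rangle$. By (9), each of $F-\Phi$ and $1-\Phi$ has modulus at most $2\varepsilon'$ on a boundary segment of length $2$. The two-constants theorem gives $|1-F(1/4)|\le4\varepsilon'^{\,c}$ for an absolute $c>0$. Thus $\|V_{1/4}^*\xi\|\ge1-4\varepsilon'^{\,c}$.

Now take $R,X_1,X_2$ from Lemma 4 for a small $\varepsilon'$, and put $X=X_1X_2$. Apply the above to $(B,C)=(X_2,X_1)$ and to $(X_1,X_2)$. Both cases have the same $M,\sigma,\xi$. Let $U$ be the tensor product of the two isometries $g^\flat$. Then $P$ is the average of the two maps $\mathcal E$, and $T$ is the average of the two operators $V_{1/4}V_{1/4}^*$. Hence $\langle\xi,T\xi\rangle>1-\varepsilon$. ∎

## 5. Exchangeable states

A state on $\bigcup_IM_I$ is *exchangeable* if it is invariant under finite permutations of the legs.

**Proposition 6.** *There is an exchangeable state $\varphi$, normal on each single leg, with $\varphi(k)\ne0$ for some self-adjoint $k\in\operatorname{End}(W\otimes W)$ finite in both legs.*

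*Proof.* Suppose not. Take the data of Proposition 5 with $\|T\|>2^{-\delta/2}$. For $h\in\operatorname{End}(R\otimes X)$ put $h^{(n)}=\frac1n\sum_jh_j$ on $R\otimes X^{\otimes n}$. Call $h\ge0$ *dilute* if $\operatorname{Tr}_Rh$ is bounded and
$$\|\operatorname{Tr}_R((h^{(n)})^2)\|=O(n^{-\delta}).$$

*Step 1: dilute elements have no common kernel.* Let $y$ be a morphism out of $R\otimes X$ finite in both legs. Put $h=y^*y$ and $k=\operatorname{Tr}_R(h_1h_2)$. By Lemma 1(d), $k$ is self-adjoint and flip-invariant. Bending $R$ gives $k=y_1^{\flat*}y_1h_2^\flat$, so $k$ is finite in leg $1$ by (R2). With $H_n$ as in Section 3,
$$0\le n^2\operatorname{Tr}_R((h^{(n)})^2)=2H_n+O(n).\tag{10}$$

For $a\in\operatorname{End}(X)$, let $a^{(n)}$ be its average over $n$ legs. By Lemma 1(b), $a\mapsto a^{(n)}$ is an order embedding. By Hahn–Banach,
$$\alpha_n=\inf\{\omega_X(a):a^{(n)}\ge H_n/\tbinom n2\}$$
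is the maximum of $\varphi(k)$ over symmetric states on $n$ legs with marginal $\omega_X$. Weak\* compactness and our assumption give $\alpha_n\to0$.

By (10), every admissible $a$ satisfies $a\ge-O(1/n)$. Adding scalars, we find admissible $a_n\ge0$ with $\omega_X(a_n)\to0$. Given $\eta>0$, choose a subsequence with $\sum_ll\,\omega_X(a_{n_l})<\eta$. Let $c$ be the decreasing limit of $(1+\sum_{l\le L}l\,a_{n_l})^{-1}$, and put $p=1_{[1/2,1]}(c)$. As in Goldstein's maximal lemma, $\omega_X(1-c)\le\eta$ and $c^{1/2}a_{n_l}c^{1/2}\le1/l$. Hence
$$\omega_X(1-p)\le2\eta,\qquad\|pa_{n_l}p\|\le2/l.$$

So the compression of $k$ to $pX\otimes pX$ has $e_\infty\le0$. By Theorem 2, its $H_n$ is at most $O(n^{2-\delta})$. The same bound holds on $X^{\otimes n}$, as one sees by splitting each leg as $pX\oplus(1-p)X$. By (10), $php$ is dilute. Letting $\eta\to0$ and using (S) proves Step 1.

*Step 2: diluteness is invariant under the modular group of $\sigma$.* On $R\otimes X^{\otimes n}$, consider the weight that applies $\omega_X$ to leg $j$ after tracing out all other legs. By (H1), its modular group acts on $h_j$ as that of $\sigma$, and commutes with $\operatorname{Tr}_R$. It fixes $h_i$ for $i\neq j$. Composing these $n$ automorphisms proves the claim.

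*Step 3.* Iterate $U$ along a binary tree of depth $m$, and put $n=2^m$. This gives an isometry $U_m$, not involving $R$, with $P^m(h)=U_m^*h^{(n)}U_m$. For dilute $h$,
$$\|T^m\iota(h)\|^2\le\sigma(P^m(h)^2)\le\|\operatorname{Tr}_R((h^{(n)})^2)\|=O(2^{-\delta m}).$$
Thus $\iota(h)$ lies in the spectral subspace $\mathcal K$ of $T$ for $[0,2^{-\delta/2}]$.

Let $q$ be the join of the supports of these positive vectors. By Step 2, $q$ is in the centralizer of $\sigma$. Hence $\iota((1-q)h)=0$ for all dilute $h$, and Step 1 gives $q=1$.

A countable weighted sum of the $\iota(h)$ is therefore a cyclic positive vector $\zeta_0\in\mathcal K$. Since $T$ preserves the positive cone, $0\le\zeta\le\zeta_0$ implies $\|T^m\zeta\|\le\|T^m\zeta_0\|$, so $\zeta\in\mathcal K$. Such vectors include $\Delta_{\zeta_0}^{1/4}a\zeta_0$ for $0\le a\le1$, and so are total. Hence $\|T\|\le2^{-\delta/2}$, a contradiction. ∎

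**Proposition 7.** *There is an exchangeable state that is normal on every $M_I$.*

*Proof.* Take $\varphi,k$ from Proposition 6, with legs numbered $0,1,2,\dots$. First,
$$\varphi(a)\le\|\operatorname{Tr}_ja\|\qquad(a\in(M_{I\cup j})_+,\ I\ne\emptyset,\ j\notin I).\tag{11}$$
To see this, take $m$ disjoint copies $I_r$ of $I$, and let $y_r$ be $a^{1/2}$ acting on $I_r\cup j$. By (R4), $\|y_ry_s\|\le\|\operatorname{Tr}_ja\|$ for $r\ne s$. Hence
$$m\varphi(a)\le\Big\|\sum y_r^2\Big\|=\|(y_ry_s)_{rs}\|\le\|a\|+m\|\operatorname{Tr}_ja\|.$$
Let $m\to\infty$.

Let $\Theta$ be the GNS vector of $\varphi$. Let $p_I$ project onto the vectors whose functionals are normal on $M_I$. It commutes with $M_I$, decreases with $I$, and satisfies $p_{\{0\}}\Theta=\Theta$. We claim:

(\*) If $0\in I$, $j\notin I$, and $y\in M_{\{0,j\}}$ is finite in leg $j$, then $yp_I\Theta$ is normal on $M_{I\cup j}$.

The singular part of $\varphi|_{M_I}$ vanishes on a net of projections $f\uparrow1$ [Ta, III.3]. For these, $f\Theta=fp_I\Theta\to p_I\Theta$. So it suffices to treat $yf\Theta$. Let $a_\alpha\downarrow0$ be a bounded net, and put $b_\alpha=fy^*a_\alpha yf$. Then $\operatorname{Tr}_jb_\alpha\downarrow0$. Its spectral projections $g_\alpha\in fM_If$ for $[0,\varepsilon]$ satisfy $g_\alpha\Theta\to f\Theta$. By (11), $\varphi(g_\alpha b_\alpha g_\alpha)\le\varepsilon$. Hence $\varphi(b_\alpha)\to0$, proving (\*).

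Let $z_j$ be the limit, in the GNS representation, of the finite projections of Lemma 1(a) acting on legs $0,j$. Then $z_j\ge p_{\{0,j\}}$, and (\*) gives $z_jp_I\Theta=p_{I\cup j}\Theta$ whenever $0\in I$.

Let $\mathcal K_n$ be the closed span of the $p_I\Theta$ with $I\supset\{0,\dots,n\}$. On $\mathcal K_0$ the $z_j$ form a classical exchangeable sequence of commuting projections. Their averages therefore converge strongly to an operator $z\ge0$. By (\*), $0\ne k\Theta=kp_{\{0,1\}}\Theta$, so $z\Theta\ne0$. For a small $c>0$ put
$$\Theta_n=1_{[c,1]}(z)\,z^{-n/2}z_1\cdots z_n\Theta\in\mathcal K_n .$$
Its functional $\psi_n$ on $M_{\{0,\dots,n\}}$ is normal and symmetric in legs $1,\dots,n$, and $\psi_0\neq0$.

On $\mathcal K_n$ we have $z_j=p_{\{0,\dots,n,j\}}$. So the compression to $\mathcal K_n$ of any $a\in M_{\{0,\dots,n\}}$ commutes with every $z_j$. In the expression $\psi_{n+1}(a)=\langle\Theta_n,a\,z_{n+1}z^{-1}\Theta_n\rangle$, exchangeability lets us replace $z_{n+1}$ by $z$. Thus $\psi_{n+1}(a)=\psi_n(a)$. Normalize and forget leg $0$. ∎

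## 6. Fibre functors

A *fibre functor* is a normal symmetric tensor \*-functor from $\mathcal C$ to the measurable Hilbert bundles over a standard measure space $(S,\mu)$.

**Theorem 8.** *$\mathcal C$ has a faithful fibre functor.*

*Proof. Step 1: the tail category.* This is a categorical version of the observables at infinity of Lanford and Ruelle. Take $\psi$ from Proposition 7, on legs $1,2,\dots$, and adjoin a formal unit $\mathbf1$ to the objects. Let $\mathcal H(Z)$ be the separated completion of
$$\bigcup_n\operatorname{Hom}(W^{\otimes n},Z\otimes W^{\otimes n})$$
for the inner product $\psi(b^*b')$. For each $I$, the morphisms $Y\otimes W^{\otimes I}\to Z\otimes W^{\otimes I}$ act normally from $\mathcal H(Y)$ to $\mathcal H(Z)$. Let $\mathcal D_m(Y,Z)$ be the weak closure of those with $I\subset[m,\infty)$, and put $\mathcal D=\bigcap_m\mathcal D_m$.

An isometry $V\otimes W\to W$ on leg $1$ embeds $\mathcal H(V\otimes Z)$ into $\mathcal H(Z)$. It intertwines $1_V\otimes a$ with $a$ when $1\notin I$. So $a\mapsto1_V\otimes a$ extends normally to $\mathcal D_2$ and preserves $\mathcal D$. Morphisms of $\mathcal D$ on different objects commute: approximate one by morphisms with finite support, and the other by morphisms supported further out.

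Hence $\mathcal D$ is a symmetric W\*-tensor category with unit, and $\mathcal C\to\mathcal D$ is a normal symmetric tensor functor. It does not kill $W$, since there is an isometry $W\to W\otimes W$. The commutative algebra $\operatorname{End}_{\mathcal D}(\mathbf1)$ acts on a separable Hilbert space, so it is some $L^\infty(S,\mu)$. Complete $\mathcal D$ under subobjects and countable sums.

*Step 2: dualizable objects.* For $r:\mathbf1\to Z\otimes Z'$ with flip $r'$, put
$$a=(1\otimes r'^*)(r\otimes1)\in\operatorname{End}(Z),\qquad a'=(1\otimes r^*)(r'\otimes1)\in\operatorname{End}(Z').$$
By symmetry these are self-adjoint, and $(a\otimes1)r=(1\otimes a')r$. Call $Z$ *even* if $a=1$ and $a'=1$ for some $r$. Even objects are closed under finite sums, tensor products and conjugates.

For any $r$ and $c>0$, the subobject $1_{[c,\infty)}(a)Z$ is even: replace $r$ by $(a^{-1/2}1_{[c,\infty)}(a)\otimes1)r$. Applying this to $(q\otimes1)r$, for a projection $q$, shows that subobjects of even objects are even.

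For $t:Y\otimes W\to Z\otimes W$, let $t_j$ use leg $j$. Its matrix coefficients between finitely supported vectors are eventually independent of $j$. So $t_j$ converges weakly to some $\mathbb E(t)\in\mathcal D(Y,Z)$, and $\mathbb E$ is normal.

Let $Z\in\mathcal C$, let $e\in\operatorname{End}(Z\otimes W)$ be a $Z$-finite projection, and put $r=\mathbb E(e^\flat):\mathbf1\to Z\otimes\bar Z$. For $i\ne j$, (R4) reads $e_ie_j=e_j^{\flat*}e_i^\flat$. In the limit, $a=\mathbb E(e)^2$. As $e\uparrow1$, we have $\mathbb E(e)\uparrow1$. Thus the even subobjects of $Z$ have join $Z$. By polar decomposition and exhaustion, $Z$ is a countable sum of even objects.

*Step 3: Doplicher–Roberts with parameters.* Write $L^\infty(S)=C(K)$, with $K$ extremally disconnected. Take a small model $\mathcal D_0$ of the category of even objects.

Specializing $\mathcal D_0$ at $x\in K$ and adding subobjects gives a symmetric tensor C\*-category with conjugates and simple unit. By [DR], every such category has a symmetric tensor \*-functor to finite-dimensional super Hilbert spaces. There the operator $a$ of Step 2 is nonpositive on the odd part. So the functor takes values in ordinary Hilbert spaces. It sends an even object $V$ to a space of dimension $d_V(x)=(r^*r)(x)$, which is locally constant in $x$.

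Consider all pairs consisting of a point $x$ and such a functor with $V\mapsto\mathbb C^{d_V(x)}$. A pair is specified by bounded matrices, for the morphisms and the unitary tensor constraints, subject to closed conditions. So the pairs form a compact Hausdorff space mapping onto $K$. By Gleason's theorem [Gl], this surjection has a continuous section.

The section is a $C(K)$-linear symmetric tensor functor $F$ from $\mathcal D_0$ to Hilbert bundles over $S$. It is faithful and normal, because $\operatorname{tr}F(b)=r^*(b\otimes1)r$. It therefore extends to countable sums. By Step 2 we obtain a nonzero fibre functor on $\mathcal C$.

*Step 4: faithfulness.* Let $\mathcal C'$ consist of the objects killed by every fibre functor. It is a tensor ideal. It is closed under conjugation, since $Z\mapsto\overline{F(\bar Z)}$ is a fibre functor whenever $F$ is. If it is nonzero, it is itself a densely rigid tensor category, by Lemma 1(b).

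Every object splits as $V'\oplus V''$, where $V'\in\mathcal C'$ and $V''$ has no nonzero morphism into $\mathcal C'$. Nor does $V''\otimes Y$ have one, since otherwise we could bend a nonzero finite one. So $V\mapsto V'$ is a symmetric tensor functor. Composing it with a nonzero fibre functor on $\mathcal C'$ gives a contradiction.

Hence $\mathcal C'=0$. By separability, countably many fibre functors are jointly faithful. Take the disjoint union of their bases. ∎

## 7. The groupoid

Fix a faithful fibre functor $F$ over $(S,\mu)$, and discard the set where $F(W)$ vanishes. Put $\mathcal A=L^\infty(S)$.

**Lemma 9.** *There are a generator $\Omega$, a normal unital embedding $\mathcal A\subset\operatorname{End}(\Omega)$, and morphisms $t_\xi:\Omega\to Z\otimes\Omega$, linear in the bounded sections $\xi$ of $F(Z)$. Their ranges are total, and for $a\in\mathcal A$,*
$$t_\eta^*t_\xi=\langle\eta,\xi\rangle,\quad t_{a\xi}=t_\xi a=(1\otimes a)t_\xi,\quad t_{F(f)\xi}=(f\otimes1)t_\xi,\quad t_{\xi\otimes\eta}=t_\xi t_\eta=t_\eta t_\xi .$$

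*Proof.* Let $L^2(A,B)$ be the off-diagonal corner of the standard form of $\operatorname{End}(A\oplus B)$. By (H2) and (R1), $\ell(y)\zeta\mapsto y^\flat\zeta$ defines an isometry
$$L^2(A\otimes Y,B)\to L^2(A,B\otimes\bar Y).$$
Define it first for $A=Y=W$, then pass to corners. It is onto by (R3) and Lemma 1(a). It is natural in $A$ by (H2). It is natural in $B$ and $Y$ by (R2) and the centralizer property. It is multiplicative in $Y$ by (R3).

Put $H(U,A)=L^2(\bar U,A)$. We thus have natural multiplicative unitaries $H(U,Z\otimes A)\cong H(Z\otimes U,A)$.

Every normal \*-functor from $\mathcal C$ to separable Hilbert spaces has the form $H(-,\Omega)$. Bounded natural transformations $H(-,A)\to H(-,B)$ are exactly the morphisms $A\to B$ [HNP]. Let $\Omega$ represent the functor of $L^2$-sections of $F$. It is a generator because $F$ is faithful.

Multiplication by $\mathcal A$ gives the embedding. The natural transformation $\zeta\mapsto\xi\otimes\zeta$, from $H(U,\Omega)$ to $H(Z\otimes U,\Omega)\cong H(U,Z\otimes\Omega)$, gives $t_\xi$. The stated properties are those of pointwise tensor multiplication. ∎

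### Construction

For bounded sections $\xi,\eta$ of $F(Z)$, put $c(\eta,\xi)=(\eta^*\otimes1)F(t_\xi)$, an operator field on $F(\Omega)$. Testing on the $t_\zeta$ shows that $t_\xi t_{\xi'}^*=t_{\xi'}^*t_\xi$ as morphisms $Z'\otimes\Omega\to Z\otimes\Omega$. So the $c(\eta,\xi)$ commute with each other and with each other's adjoints.

Together with the diagonal copy of $\mathcal A$ and the copy $F(\mathcal A)$, they generate a commutative von Neumann algebra $L^\infty(\Gamma,\nu)$. The two copies of $\mathcal A$ give maps $r,s:\Gamma\to S$ with $r_*\nu\sim\mu\sim s_*\nu$.

Choose a countable weakly dense tensor \*-subcategory $\mathcal C_0$ whose objects are the tensor words in $W$ and $\Omega$. Include the $t_{e_i}$, for measurable orthonormal bases $(e_i)$ of the corresponding bundles. Include also a countable family in $\mathcal A$ separating the points of $S$. After discarding a null set, each $F_x$ is a symmetric tensor \*-functor on $\mathcal C_0$.

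Let $\mathcal G$ be the standard Borel groupoid whose arrows $y\to x$ are the unitary monoidal isomorphisms $F_y\to F_x$ on $\mathcal C_0$.

By Lemma 9, for almost every $\gamma\in\Gamma$ the matrix $(c(e_i,e_j)(\gamma))$ is a unitary $F_{s(\gamma)}(Z)\to F_{r(\gamma)}(Z)$, natural and monoidal in $Z\in\mathcal C_0$. These functions, with $r$ and $s$, generate $L^\infty(\Gamma)$. So we may take $\Gamma=\mathcal G$, and then
$$c(\eta,\xi)(\gamma)=\langle\eta(r\gamma),\gamma\,\xi(s\gamma)\rangle .$$

Disintegrate $\nu=\int\nu^xd\mu(x)$ over $r$. For almost every $x$, the space $F_x(\Omega)$ carries a spectral measure $P^x$ on $\mathcal G^x$ in the class of $\nu^x$. It is determined by
$$\int\langle v,\gamma e_i(s\gamma)\rangle\,dP^x=(v^*\otimes1)F_x(t_{e_i}),\qquad\int a(s\gamma)\,dP^x=F_x(a).$$
The right sides involve only the functor $F_x$ on $\mathcal C_0$. So, after discarding a null set of units, every arrow $\gamma:y\to x$ satisfies $\gamma P^y(B)\gamma^*=P^x(\gamma B)$. In particular, $\gamma\nu^y\sim\nu^x$.

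The image of $\int\nu^x\times\nu^xd\mu$ under $(\gamma,\gamma')\mapsto\gamma^{-1}\gamma'$ is invariant under inversion. It is equivalent to $\int\nu^yd(s_*\nu)(y)$, and hence to $\nu$. Thus the class of $\nu$ is symmetric and left invariant. By Hahn's theorem [Hah], after discarding another null set there is a proper Haar system with $\lambda^x\sim\nu^x$. So $\mathcal G$ is a measured groupoid.

By density of $\mathcal C_0$, every element of $F(\operatorname{End}W)$ is equivariant. So $F$ lifts to a faithful symmetric tensor functor from $\mathcal C$ to the representations of $\mathcal G$.

### Proof of Theorem A

*Fullness.* Let $Q$ be an equivariant operator field on $F(Z)$. Define $\tilde Q\in\operatorname{End}(Z\otimes\Omega)$ by $\tilde Qt_\xi=t_{Q\xi}$. Equivariance says $c(\eta,Q\xi)=c(Q^*\eta,\xi)$, that is, $F(\tilde Q)=Q\otimes1$.

By faithfulness, the two copies of $\tilde Q$ on $Z\otimes\Omega\otimes\Omega$ coincide. Let $a\in\operatorname{End}(Z\otimes\Omega)_+$ have bounded partial trace. Then (T) gives
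$$\operatorname{Tr}_\Omega(\tilde Q^*a\tilde Q)\otimes1_\Omega=\tilde Q^*(\operatorname{Tr}_\Omega(a)\otimes1_\Omega)\tilde Q .$$
Hence $Q^*F(\operatorname{Tr}_\Omega a)Q\in F(\operatorname{End}Z)$. By Lemma 1(a) and faithfulness of the trace, the elements $\operatorname{Tr}_\Omega a$ span a weakly dense ideal. So $Q^*Q\in F(\operatorname{End}Z)$. Such elements span all equivariant fields, so $F$ is full.

*Essential image.* We use Fell absorption. Suppose a representation $H$ carries covariant spectral measures $P^x$ on $\mathcal G^x$, and $\pi$ has nonzero fibres. Then $\int\pi(\gamma)\,dP^x(\gamma)$ identifies $\pi\otimes H$ with
$$\bigoplus_{i\ge1}P(s^{-1}\{\dim\pi\ge i\})H.$$
This contains $H$ and is contained in a multiple of $H$. Apply this to $(\pi,H)=(\lambda,F(\Omega))$ and to $(F(\Omega),\lambda)$. Each of $\lambda$ and $F(\Omega)$ is then contained in a countable multiple of the other. Since $\Omega$ is a generator, the essential image is $\operatorname{Rep}_\lambda(\mathcal G)$.

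*Uniqueness.* Suppose $\mathcal C\simeq\operatorname{Rep}_\lambda(\mathcal G_i)$ for $i=1,2$, with forgetful functors $F_i$ and regular objects $\Omega_i$. Run the construction with $F=F_1\sqcup F_2$ and $\Omega=\Omega_1\oplus\Omega_2$. Use the maps $(t_\xi v)(\gamma)=\gamma\xi(s\gamma)\,v(\gamma)$, which satisfy Lemma 9.

On $F_i(\Omega_i)$, the operator $c(\eta,\xi)$ is multiplication by the coefficient function on $\mathcal G_i$. So the natural injective homomorphism $\mathcal G_i\to\mathcal G|_{S_i}$ preserves measure classes. Its image is a conull subgroupoid, and so contains the reduction to a conull set of units [Ra]. Each $F_i(\Omega_j)$ has full support, so almost every orbit meets both of these sets. This is the required Morita equivalence. ∎

### Proof of Theorem B

Necessity holds because $\operatorname{End}_G(Y)\bar\otimes\operatorname{End}_G(Z)$ acts faithfully and normally on $Y\otimes Z$.

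Conversely, take $\mathcal G$ as constructed above. The joint spectral measure of $\mathcal A\otimes\mathcal A$ on $F(\Omega\otimes\Omega)$ has class $\int s_*\nu^x\times s_*\nu^x\,d\mu(x)$, which is concentrated on the orbit relation. By hypothesis it is equivalent to $\mu\times\mu$. So some $x$ has a conull orbit.

Put $G=\mathcal G_x^x$. A measurable choice of arrows $y\to x$ identifies a conull reduction of $\mathcal G$ with $S'\times G\times S'$. The measure $\nu^x$ projects to a left quasi-invariant measure on the standard Borel group $G$. By the Mackey–Weil theorem, $G$ is a second countable locally compact group.

Restriction to $G$ is an equivalence of representation categories [Ra], and it sends $\lambda$ to a multiple of $L^2(G)$. Hence $\mathcal C\simeq\operatorname{Rep}_\lambda(G)$.

For two groups, the uniqueness argument above gives a Borel isomorphism. Such an isomorphism is automatically a homeomorphism. ∎
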